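\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\fa{{\mathfrak a}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\title[Frobenius liftings and int-amplified endomorphisms]{Frobenius liftings of varieties admitting an int-amplified endomorphism}
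\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal projective variety in characteristic zero with an int-amplified endomorphism. We prove that, for large $p$, the reduction of $X$ modulo $p$ lifts modulo $p^2$ together with its Frobenius morphism if and only if it is globally $F$-split, if and only if an abelian variety attached to $X$ has ordinary reduction. No assumption on the dimension or the singularities is made.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal projective variety over an algebraically closed field of characteristic zero. A surjective endomorphism $f$ of $X$ is \emph{int-amplified} if $f^*H-H$ is ample for some ample divisor $H$. Yoshikawa made the following conjecture.

\begin{conj}[{\cite[Conjecture 1.3]{Yos19}}]\label{conj}
If $X$ has an int-amplified endomorphism, then it is of dense globally $F$-split type.
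\end{conj}

He proved it for surfaces and deduced that such surfaces are of Calabi--Yau type \cite[Theorem 1.4]{Yos19}. Kawakami and Totaro \cite{KT} showed that an $F$-pure Fano variety with an int-amplified endomorphism of degree prime to $p$ is globally $F$-split. The Calabi--Yau property is known in every dimension when $X$ is $\Q$-Gorenstein or of klt type \cite[Corollary 1.3]{Yos26}.

In this paper we treat all dimensions and prove a stronger conclusion. A variety over an algebraically closed field $\kappa$ of characteristic $p$ is \emph{$F$-liftable} if it has a flat lifting over $W_2(\kappa)$ to which its Frobenius morphism lifts. For normal varieties this implies global $F$-splitting, and it is far more restrictive. For instance, every Fano manifold is globally $F$-split modulo large primes, whereas a smooth quadric threefold is not $F$-liftable \cite{BTLM}. Achinger, Witaszek and Zdanowicz \cite{AWZ} conjectured that smooth projective $F$-liftable varieties are \'etale quotients of toric bundles over ordinary abelian varieties.

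Among the quasi-\'etale covers of $X$, choose one whose resolutions have the largest irregularity, and let $A(X)$ be the Albanese variety of such a resolution. Two covers are dominated by a third, so $A(X)$ is well defined up to isogeny. In our situation the maximum exists and is at most $\dim X$ (Lemma \ref{cover}).

\begin{thm}[Theorem \ref{main'}]\label{main}
Suppose that $X$ has an int-amplified endomorphism. Fix models of $X$ and $A(X)$ over a finitely generated $\Z$-algebra $\Lambda$. Then, for every closed point $\mu$ of a dense open subset of $\Spec\Lambda$, the following are equivalent.
\begin{enumerate}
\item $X_{\bar\mu}$ is $F$-liftable.
\item $X_{\bar\mu}$ is globally $F$-split.
\item $A(X)_{\bar\mu}$ is ordinary.
\end{enumerate}
\end{thm}

We say that $X$ is of \emph{dense $F$-liftable type} if (1) holds for a dense set of closed points.

\begin{cor}\label{cor}
Suppose that $X$ has an int-amplified endomorphism.
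\begin{enumerate}
\item If $\dim A(X)\le2$, then $X$ is of dense $F$-liftable type. This covers all surfaces, all threefolds that are not Q-abelian, and all varieties of Fano type.
\item $X$ is of Calabi--Yau type.
\end{enumerate}
\end{cor}

We do not prove Conjecture \ref{conj} unconditionally. Applied to abelian varieties, it asserts that they have a dense set of ordinary reductions, which is open from dimension three on. Theorem \ref{main} shows that this is the only obstruction. In dimensions at most $n$, that assertion is equivalent both to Conjecture \ref{conj} and to its strengthening to dense $F$-liftable type.

The proof has three parts. The first removes the bad singularities.

\begin{thm}[Theorem \ref{structure'}]\label{structure}
Let $f$ be an int-amplified endomorphism of $X$. There are a quasi-\'etale cover $\widetilde X\to X$, a birational morphism $\widehat X\to\widetilde X$ and an algebraic fiber space $\widehat X\to A$, all equivariant under an iterate of $f$, such that $A$ is isogenous to $A(X)$ and $\widehat X$ is of Fano type over $A$.
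\end{thm}

For $\Q$-factorial klt $X$ this is due to Yoshikawa \cite{Yos20}. We follow his use of towers of Mori fiber spaces, together with an idea of Koll\'ar and Xu \cite{KX}. As no equivariant klt model is given, we work with a sequence of klt models joined by finite morphisms.

The second part produces the Frobenius liftings. A Frobenius lifting behaves like a vector field, and can be pushed forward by the trace of $f$. The trace absorbs poles along the ramification divisor, as it does for splittings in \cite[\S4.1]{Yos19} and \cite{KT}.

\begin{thm}[Theorem \ref{fano'}]\label{fano}
A klt Fano variety with an int-amplified endomorphism has $F$-liftable reduction at all closed points of a dense open subset of $\Spec\Lambda$.
\end{thm}

Finally, we show that the anticanonical model of $\widehat X$ over $A$ becomes, after an isogeny, a fiber bundle whose structure group is a torus (Theorem \ref{bundle}). The argument extends that of Amerik \cite{Ame} for projective bundles. It lets us combine the liftings of the fiber and of the base.

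Preliminaries are collected in \S2. Theorem \ref{structure} is proved in \S3, the other two parts in \S4, and Theorem \ref{main} in \S5.

\medskip
{\bf Notation and Terminology.}
\begin{itemize}
\item Varieties are normal. By the Lefschetz principle, we work over $\C$ in characteristic zero. For reduction modulo $p$, Fano type and Calabi--Yau type we follow \cite[\S2]{Yos19}. \emph{Almost all $\mu$} means all closed points of a dense open subset of $\Spec\Lambda$. We enlarge $\Lambda$ freely.
\item $R_\varphi$ is the ramification divisor of a finite morphism $\varphi$.
\item $a(v;X,B)$ is the log discrepancy of a valuation $v$. The prefix ``sub'' allows negative coefficients in $B$.
\item A Q-abelian variety is one with a quasi-\'etale cover by an abelian variety.
\item Degrees of divisors refer to a fixed very ample divisor.
\end{itemize}

\section{Preliminaries}

\subsection{Finite morphisms and fibrations}

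\begin{lem}[{cf.~\cite[Lemma 1.1]{FG}}]\label{norm}
Let $\varphi\colon Z\to Z'$ be finite surjective of degree $d$, let $K_Z+B$ be $\Q$-Cartier, and put $B'=\varphi_*(B+R_\varphi)/d$. Then $K_{Z'}+B'\sim_\Q\varphi_*(K_Z+B)/d$ is $\Q$-Cartier. For a divisorial valuation $w$ of $K(Z')$, the number $a(w;Z',B')$ is an average of the $a(v;Z,B)$ over the extensions $v$ of $w$, with positive weights independent of $B$. In particular, if $Z$ is $\Q$-factorial and klt, so is $Z'$.
\end{lem}

\begin{proof}
Norms of Cartier divisors are Cartier. On the Galois closure, the crepant pullback of $(Z',B')$ is the average of the conjugates of the crepant pullback of $(Z,B)$.
\end{proof}

\begin{lem}\label{amalg}
Let $K'\subset K$ be a finite extension in characteristic zero. Let $M'$ be a subfield algebraically closed in $K'$, and let $M\subset K$ be finite over $M'$. If valuations $w$ of $K'$ and $u$ of $M$ agree on $M'$, then they have a common extension to $K$.
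\end{lem}

\begin{proof}
Let $N$ be the Galois closure of $M/M'$. The group $\mathrm{Gal}(K'N/K')=\mathrm{Gal}(N/M')$ is transitive on the extensions of $w|_{M'}$ to $N$.
\end{proof}

We use the canonical bundle formula in the following form, given by \cite[Theorem 4.1]{Amb} and its proof. Let $(Z,B)$ be a projective klt pair and $\rho\colon Z\to\bar Z$ an algebraic fiber space with $K_Z+B\sim_\Q\rho^*D$. Then there is a klt pair $(\bar Z,\bar B)$ with $K_{\bar Z}+\bar B\sim_\Q D$ which dominates the discriminant b-divisor. Thus, for divisorial $v$,
\begin{equation}\label{cbf}
a(v|_{K(\bar Z)};\bar Z,\bar B)\le a(v;Z,B).
\end{equation}

\subsection{$F$-liftable varieties}
Here the base field $\kappa$ is algebraically closed of characteristic $p$. The material is essentially known; see \cite{MS,Zda,AWZ}. Put $\gamma(a,b)=(a^p+b^p-(a+b)^p)/p\in\Z[a,b]$. A \emph{$\delta$-map} of a function field $K$ is a map $\delta\colon K\to K/K^p$ with
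\[
\delta(a+b)=\delta a+\delta b+\gamma(a,b),\qquad \delta(ab)=a^p\delta b+b^p\delta a .
\]
It is \emph{regular} at $x\in X$ if $\delta(\cO_{X,x})\subset\cO_{X,x}/\cO_{X,x}^p$.

\begin{lem}\label{delta}
A variety $X$ is $F$-liftable if and only if $K(X)$ has a $\delta$-map that is regular in codimension one. In this case $X$ is globally $F$-split, and the $\delta$-map is regular everywhere.
\end{lem}

\begin{proof}
Given a lifting, write $\widetilde F(a)=a^p+p\delta(a)$. Adding $pb$ to $a$ adds $b^p$ to $\delta(a)$, so we obtain an everywhere regular $\delta$-map.

Conversely, let $\delta$ be everywhere regular. The Witt vectors $(a,b)\in W_2\cO_X$ with $b\equiv\delta a$ modulo $\cO_X^p$ form a $W_2(\kappa)$-subalgebra. Since $p(a,b)=(0,a^p)$, it is a flat lifting of $\cO_X$. It is stable under $(a,b)\mapsto(a^p,b^p)$.

If $\delta$ is regular in codimension one, it is regular on the smooth locus, where $F_*\cO_X/\cO_X$ is locally free. Smooth $F$-liftable varieties are $F$-split \cite{MS,AWZ}, so $X$ is globally $F$-split. Then $F_*\cO_X/\cO_X$ is a summand of $F_*\cO_X$, hence reflexive, and $\delta$ is regular everywhere.
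\end{proof}

\begin{lem}\label{descend}
Let $Y$ be $F$-liftable. Then so is $X$ if there is a birational contraction $Y\dashrightarrow X$, a finite surjective morphism $Y\to X$ of degree prime to $p$, or a torsor $Y\to X$ under a torus.
\end{lem}

\begin{proof}
The first case follows from Lemma \ref{delta}. In the other two, compose $\delta$ with the normalized trace or with the projection to weight zero. Both are $\cO_X$-linear retractions that send $p$-th powers to $p$-th powers.
\end{proof}

\section{MMP along an endomorphism}

In this section $f$ is an int-amplified endomorphism of degree $d$ of a projective variety $X$ of dimension $n$. We put $L=f_*/d$. A \emph{branch divisor} is a prime divisor $f^j(Q)$, where $j\geq1$ and $Q$ is a component of $R_f$.

\subsection{Descent of models}

\begin{defn}
Let $\varphi\colon Z\to Z'$ be finite surjective. It is \emph{$\Cl$-bijective} if $\varphi^*\colon\Cl(Z')_\Q\to\Cl(Z)_\Q$ is bijective; injectivity is automatic. A prime divisor $P$ over $Z$ is \emph{unsplit} if $\ord_P$ is the only extension of its restriction to $K(Z')$. Given a sequence $Z=Z_0\to Z_1\to\cdots$ of finite surjective morphisms, $P$ is \emph{saturated} if it is unsplit for every $Z\to Z_l$. On $X$ we use the sequence of iterates of $f$.
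\end{defn}

\begin{lem}\label{basic}\
\begin{enumerate}
\item $L^m\to0$ on $N^1(X)_{\mathbb R}$, and $\deg L^mD\to0$ for every Weil divisor $D$.
\item $f$ is $\Cl$-bijective.
\item A saturated prime divisor $Q$ on $X$ satisfies $(f^j)^*Q=eQ$ for some $j\ge1$ and $e>1$. In particular it is a branch divisor.
\item There are effective $\Q$-divisors $B_m\geq\sum_{j=1}^mL^jR_f$ and $H_m$ such that $K_X+B_m$ and $H_m$ are $\Q$-Cartier, their classes tend to $0$, and $(X,B_m-H_m)$ is sub-klt.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take an ample $H$ and $\lambda>1$ with $f^*H-\lambda H$ ample. Then $L^mH$ and $\lambda^{-m}H-L^mH$ are nef, which gives the first claim. The second follows because every effective divisor is bounded above by an effective Cartier divisor.

(2) For a resolution $X^\sharp$, the group $\Cl(X)$ is an extension of a finitely generated group by $\Pic^0(X^\sharp)$. The map $f^*$ restricts to an isogeny of $\Pic^0(X^\sharp)$ and is injective on $\Cl(X)_\Q$. So it is bijective on $\Cl(X)_\Q$.

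(3) Put $Q_j=f^j(Q)$ and $(f^j)^*Q_j=e_jQ$. Then $L^jQ=Q_j/e_j$, so $e_j\to\infty$. Hence infinitely many $Q_j$ are components of $R_f$, and $Q_a=Q_b$ for some $a<b$. Saturation gives $Q=Q_{b-a}$.

(4) Choose $B_0\ge0$ with $K_X+B_0$ Cartier, and a Cartier divisor $H_0\geq0$ with $(X,B_0-H_0)$ sub-klt. Put $B_m=L^m(B_0+R_{f^m})$ and $H_m=L^mH_0$, and apply Lemma \ref{norm}.
\end{proof}

The series $\sum L^jR_f$ is also the basic object of \cite{Yos26}. The next lemma is a variant of the equivariance arguments of Meng and Zhang \cite{MZ}.

\begin{lem}\label{descent}
Let $\varphi\colon Z\to Z'$ be a $\Cl$-bijective morphism of projective varieties.
\begin{enumerate}
\item A prime divisor contracted by a birational contraction of $Z$ is unsplit.
\item Let $\bar Z$ be projective and birational to $Z$. Suppose that every prime divisor lying on exactly one of $Z$ and $\bar Z$ is unsplit. Then $K(Z')$ has a projective model $\bar Z'$ such that $\bar Z\to\bar Z'$ is finite and $\Cl$-bijective.
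\item Let $\rho\colon Z\to\bar Z$ be an algebraic fiber space of $\Q$-factorial projective varieties. Then there are an algebraic fiber space $Z'\to\bar Z'$ and a compatible $\Cl$-bijective morphism $\bar Z\to\bar Z'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Such a divisor $P$ has Iitaka dimension zero. Since its class is a pullback, $\varphi^*\varphi_*P\sim_\Q(\deg\varphi)P$. So these divisors are equal.

(2) By hypothesis, the set of prime divisors on $\bar Z$ is a union of fibers of restriction to $K(Z')$. So we can pull back formal sums of their restrictions. Every $\Q$-divisor on $\bar Z$ is $\Q$-linearly equivalent to such a pullback, since this holds on $Z$ and unsplit divisors are pullbacks. Choose an ample Cartier divisor which is a pullback. Let $S\subset K(Z)[t]$ be its section ring, and put $S'=S\cap K(Z')[t]$. The characteristic polynomial of a homogeneous element of $S$ has coefficients in $S'$. Hence $S$ is finite over $S'$, and $S'$ is finitely generated. Take $\bar Z'=\Proj S'$.

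(3) For $H$ ample on $\bar Z$, write $\rho^*H\sim_\Q\varphi^*H'$. Then $H'$ is semiample. Its fibration $Z'\to\bar Z'$ contracts exactly the images of the curves contracted by $\rho$. So it is independent of $H$, and $\bar Z\to\bar Z'$ is finite. Every ample class on $\bar Z$ is then a pullback, and ample classes span $\Cl(\bar Z)_\Q$.
\end{proof}

\subsection{A klt model}

\begin{prop}\label{model}
After replacing $f$ by an iterate, there are birational morphisms $Y_m\to X$ $(m\geq0)$ from $\Q$-factorial klt projective varieties, and $\Cl$-bijective morphisms $Y_m\to Y_{m+1}$ lifting $f$, with the following property. Every exceptional divisor $E$ of $Y_m\to X$ is saturated, and $a(E;X,B)\le0$ whenever $B\geq0$ and $K_X+B$ is $\Q$-Cartier.
\end{prop}

\begin{proof}
By Lemma \ref{basic}(4), $\liminf_m a(v;X,B_m)\geq0$ for every divisorial $v$. Under this condition, Hashizume \cite[Theorem 1.6(1)]{Has} constructs a small projective birational morphism $W\to X$ such that $W$ is lc and $K_W$ is ample over $X$.

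We claim that, after iteration, $f$ maps lc places of $W$ to lc places, and that every divisorial lc place is unsplit. Granting this, let $Y_0$ be a $\Q$-factorial dlt modification of $W$ and apply Lemma \ref{descent}(2) repeatedly. The last assertion holds because $a(E;X,B)\le a(E;W,0)$.

\emph{Step 1: lc centers.} Let $w$ be a divisorial lc place, centered at $\xi\in W$. Computed on $W$, we have $w(B_m)\le w(H_m)\to0$. If a prime divisor $Q$ passes through $\xi$, Izumi's theorem \cite{Ree} gives $\ord_Q\le Cw$ on $\cO_{W,\xi}$ for some $C$. So the coefficient of $Q$ in $B_m$ tends to $0$. Thus no branch divisor contains an lc center of $W$.

Let $f_1\colon W_1\to W$ be the normalization of $W$ in the field extension given by $f$. It is small over the source $X$. For a pluricanonical form $\omega$ on an affine open subset of $X$, let $W_\omega\subset W$ be its affine nonvanishing locus. The quasi-affine variety $f_1^{-1}(W_\omega)\setminus R_f$ has the same prime divisors as $W_{f^*\omega}$. Hence $W_1\setminus R_f$ is an open subset of $W$.

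Let $\Xi$ be the finite set of generic points of lc centers. The sets $f_1^{-1}(\xi)$, $\xi\in\Xi$, avoid $R_f$, so they are disjoint nonempty subsets of $\Xi$. They are therefore singletons. After iteration, $f$ induces a finite endomorphism of each $\cO_{W,\xi}$, of degree $d$ and \'etale in codimension one. It preserves log discrepancies. In particular it maps lc places to lc places.

\emph{Step 2: strata.} Fix a divisorial lc place $E_1$ with center $\xi$, and put $\cO=\cO_{W,\xi}$. Let $(Y,E=\sum E_i)\to\Spec\cO$ be a dlt modification on which $E_1$ appears. The quasi-monomial valuations over $\cO$ of log discrepancy zero form the union $\Sigma$ of the cones $\sigma_T$ of monomial valuations at the strata $T$ of $E$. By Step 1, $\Sigma$ is stable under restriction and extension along $f$.

Let $\varphi_m\colon Y^{(m)}\to Y$ be the normalization in the extension given by $f^m$. It is unramified in codimension one outside $E$. Let $N_m(T)$ be the number of components of $\varphi_m^{-1}(T)$. By Abhyankar's lemma, the complete local ring at the generic point of such a component lies in a ring $\kappa'[[x_1^{1/e},\dots,x_s^{1/e}]]$, where the $x_i$ define $E$ along $T$. This has two consequences.
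\begin{enumerate}
\item[(a)] At that point, the preimage of each stratum containing $T$ is locally irreducible.
\item[(b)] Every valuation in the interior of $\sigma_T$ has an extension centered at that point. It is unique if the weights are linearly independent over $\Q$.
\end{enumerate}

\emph{Step 3: $N_m(Z)=\nu^m$ for all minimal strata $Z$, with $\nu$ constant.} Any two minimal strata are joined by a chain of direct $\mathbb P^1$-links \cite[Theorem 4.40]{Kol}. In particular they all map to $\xi$ and have the same codimension $r$.

Let $Z\ne Z'$ be directly linked. They are divisors in a stratum $T$ which maps to $\xi$, and the pair induced on $T$ is plt and log Calabi--Yau. Let $T'$ be a component of $\varphi_1^{-1}(T)$. The crepant pullback of this pair to the normalization of $T'$ is plt. Its boundary is effective, as it arises by repeated adjunction from the lc pair $(Y^{(1)},\varphi_1^{-1}(E))$. By the connectedness principle \cite[Proposition 4.37]{Kol}, it has at most two components of coefficient one. So $T'$ contains exactly one component over $Z$ and one over $Z'$. By (a), $N_1(Z)=N_1(T)=N_1(Z')$. Call this common value $\nu$.

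By (b), a valuation in $\Sigma$ of rational rank $r$ has exactly $\nu$ extensions along $f$, and these again lie in $\Sigma$ and have rational rank $r$. It therefore has $\nu^m$ extensions along $f^m$. By (b) again, $N_m(Z)=\nu^m$.

\emph{Step 4: $N_m(Z)=O(m^r)$.} We use that $f$ does not increase ratios of valuations, as for the angular distance of \cite{GR}. Let $w\in\sigma_Z$ have all weights $1$, and let $v$ be an extension of $w$ along $f^m$. The nonzero weights of $v$ are at least $d^{-m}$. If $\mathfrak p_i\subset\cO$ is the center of $E_i$, then $f^*\mathfrak p_i\subset\mathfrak p_i$, so $v(E_i)\le v(\mathfrak p_i)\le w(\mathfrak p_i)$. Thus the weights of $v$ lie in $\{0\}\cup[d^{-m},C]$, with $C$ independent of $m$.

By prime avoidance, there are $a,b\in\cO$ such that $a/b$ vanishes at the generic point of $Z$ and is a unit at the generic points of all other strata. Choose $\theta>1$ with $w(a)>\theta^2w(b)$. Let $v,v'$ be extensions of $w$ in the same cone, whose weights differ by factors of at most $\theta$. Let $v_t$ be the segment joining them. Then $\theta^{-1}w\le f^m_*v_t\le\theta w$ on $\cO$, so $(f^m_*v_t)(a/b)>0$. As $f^m_*v_t\in\Sigma$, its center on $Y$ is $Z$.

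Hence the center of $v_t$ on $Y^{(m)}$ is one of the finitely many points over the generic point of $Z$. Evaluating $v_t$ on a function that vanishes at only one of them shows that the center is locally constant in $t$. So $v$ and $v'$ have the same center. The possible weights are covered by $O(m^r)$ boxes of ratio $\theta$, and (b) gives the bound.

Steps 3 and 4 force $\nu=1$. Take a minimal stratum $Z\subset E_1$. Every component of $\varphi_1^{-1}(E_1)$ contains the unique component over $Z$. By (a), $\varphi_1^{-1}(E_1)$ is irreducible. Thus every divisorial lc place has a unique extension along $f$, which proves the claim.
\end{proof}

\subsection{Mori fiber spaces}

\begin{lem}\label{cover}
Let $q$ be the largest dimension of the MRC quotient of a quasi-\'etale cover of $X$. There are a quasi-\'etale cover $\widetilde X\to X$, a birational morphism $\widehat X\to\widetilde X$, and an algebraic fiber space $\widehat X\to A$ with rationally connected general fibers onto an abelian variety of dimension $q$, all equivariant under an iterate of $f$. Moreover, $A(X)$ exists and is isogenous to $A$.
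\end{lem}

\begin{proof}
Let $X^{(0)}\to X$ be any quasi-\'etale cover. Let $X^{(j+1)}\to X$ be a component of the normalized pullback of $X^{(j)}\to X$ by $f$. These covers are quasi-\'etale of bounded degree, and $\pi_1(X_{\rm reg})$ is finitely generated. So $X^{(a)}\simeq X^{(b)}$ for some $a<b$. Then $f^{b-a}$ lifts to $X^{(a)}$, which dominates $X^{(0)}$.

Nakayama's special MRC fibration $X^{(a)}\dashrightarrow V$ is equivariant, and its graph is equidimensional over $V$ \cite[Theorems 4.18 and 4.19]{Nak}. The variety $V$ is Q-abelian \cite[Theorem 6.3]{Men}, and its endomorphism lifts to a quasi-\'etale cover $A\to V$ by an abelian variety \cite[\S8]{CMZ}. Let $\widehat X$ be the normalized base change of the graph to $A$, and let $\widetilde X$ be the normalization of $X$ in $K(\widehat X)$. By equidimensionality, $\widetilde X\to X$ is quasi-\'etale.

Both the dimension of the MRC quotient of $X^{(0)}$ and the irregularity of its resolutions are at most $\dim A\le q$. Now choose $X^{(0)}$ realizing $q$.
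\end{proof}

\begin{thm}[Theorem \ref{structure}]\label{structure'}
In Lemma \ref{cover}, $\widehat X$ is of Fano type over $A$.
\end{thm}

A quasi-\'etale cover of $\widehat X$ is birational to one of $X$. So we may replace $X$ by $\widehat X$ without changing $q$. Take $Y_m$ as in Proposition \ref{model}. Let $\cB_m$ be the set of prime divisors on $Y_m$ that are exceptional over $X$ or are branch divisors. It contains all saturated divisors, and it maps into $\cB_{m+1}$.

Let $Y_m\dashrightarrow Z$ be dominant and let $Q$ be a prime divisor on $Y_m$. Put $v_Q=\ord_Q|_{K(Z)}$. We call $Q$ \emph{vertical} if $v_Q$ is nontrivial, and then write $v_Q=m_Q\ord_{Q_Z}$ with $Q_Z$ a prime divisor over $Z$.

\begin{defn}
Let $Z$ be a $\Q$-factorial klt projective variety such that $K(A)\subset K(Z)\subset K(Y_m)$ and $K(Z)$ is algebraically closed in $K(Y_m)$. We call $Y_m\dashrightarrow Z$ \emph{good} if the following hold.
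\begin{enumerate}
\item[(G1)] For $l\geq m$, the field $K(Z)\cap K(Y_l)$ has a projective model $Z_l$ such that $Z\to Z_l$ is finite and $\Cl$-bijective.
\item[(G2)] Every prime divisor on $Z$ is of the form $Q_Z$. As $Q$ runs over the vertical divisors that are not saturated, the $Q_Z$ are distinct divisors on $Z$.
\item[(G3)] The map is an affine morphism on an open set $U\subset Y_m$, and all prime divisors outside $U$ belong to $\cB_m$.
\item[(G4)] There are klt pairs $(Z,\Delta_k)$ with $K_Z+\Delta_k\to0$ in $N^1(Z)_{\mathbb R}$, such that $a(v_Q;Z,\Delta_k)\le1$ for $Q\notin\cB_m$ and $\limsup_k a(v_Q;Z,\Delta_k)<1$ for $Q\in\cB_m$.
\end{enumerate}
\end{defn}

For a good map, a vertical $Q$ is saturated if and only if $Q_Z$ is. Indeed, ``only if'' is Lemma \ref{amalg}. If $Q\neq Q'$ have the same image in $Y_l$, then $Q_Z\neq Q'_Z$ by (G2), and these have the same image in $Z_l$.

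\begin{lem}\label{start}
The identity of $Y_0$ is good, and the identity of every $Y_m$ satisfies \textup{(G4)}. If $Y_m\dashrightarrow Z$ is good, so is $Y_{m+1}\dashrightarrow Z_{m+1}$.
\end{lem}

\begin{proof}
For the identity only (G4) needs proof. Let $B_k'$ be the crepant pullback to $Y_m$ of the boundary $B_k$ of Lemma \ref{basic}, and $H_k'$ the pullback of $H_k$. By Proposition \ref{model}, exceptional divisors have coefficient at least $1$ in $B_k'$. Effective divisors of small degree on the klt variety $Y_m$ are klt. So there are rational $t_k\to0$ with $(Y_m,(1-t_k)t_k^{-1}H_k')$ klt. Averaging with the sub-klt boundary $B_k'-H_k'$ shows that $\Delta_k=(1-t_k)B_k'$ is klt. It satisfies (G4).

For the last assertion, (G1) is clear and (G2) follows from Lemma \ref{amalg}. For (G3), pull $U$ back to the Galois closure of $Y_m\to Y_{m+1}$, intersect its conjugates, and take the quotient. The result is affine over $Z_{m+1}$, and its complement is the image of $Y_m\setminus U$. For (G4), push the $\Delta_k$ forward by Lemma \ref{norm} and use Lemma \ref{amalg}. The strict inequality persists, because over each member of $\cB_{m+1}$ lies a divisor that is ramified or belongs to $\cB_m$.
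\end{proof}

\begin{lem}\label{step}
Suppose that $Y_m\dashrightarrow Z$ is good and some $Q_0\in\cB_m$ is vertical. Then there is a good map $Y_m\dashrightarrow\bar Z$ with $\dim\bar Z<\dim Z$.
\end{lem}

\begin{proof}
Put $P=(Q_0)_Z$. There is a rational $c>0$ with $a(P;Z,\Delta_k)\le1-c$ for large $k$. If $P$ lies on $Z$, put $Z^\flat=Z$. Otherwise $Q_0$ and $P$ are saturated, and we let $Z^\flat\to Z$ be the $\Q$-factorial extraction of $P$ \cite[Corollary 1.4.3]{BCHM}. We keep the name $\Delta_k$ for the crepant boundary on $Z^\flat$, so that $\Delta_k\geq cP$. By (G2) and the remark on saturation, $P\neq Q_Z$ for $Q\notin\cB_m$.

Choose an ample $\Q$-divisor $H$ with $H-cP$ not pseudo-effective. For a large $k_0$, add a general ample $\Q$-divisor to $\Delta_{k_0}-cP$ to get a klt boundary $\Delta$ with $K_{Z^\flat}+\Delta\sim_\Q H-cP$. The $(K_{Z^\flat}+\Delta)$-MMP with scaling of a multiple of $H$ ends with a Mori fiber space \cite{BCHM}:
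\[
Z^\flat\dashrightarrow Z^+\xrightarrow{\ \rho\ }\bar Z .
\]
On each contracted ray, $H-cP$ is negative and $(1+t)H-cP$ vanishes for some $t>0$. So $P$ is positive on every such ray.

The map $Z^+\dashrightarrow A$ is a morphism since $Z^+$ is klt, and it factors through $\rho$. Lemma \ref{descent} gives (G1) for $\bar Z$, and shows that the divisors contracted by the MMP are saturated. So $Q_Z$ survives on $Z^+$ if $Q$ is not saturated. Moreover, $\rho$ induces a bijection between its vertical prime divisors and the prime divisors of $\bar Z$ \cite[Lemma 4.10]{Yos19}. This gives (G2).

As every step is $P$-positive, $V=Z^+\setminus P$ is isomorphic to an open subset of $Z^\flat\setminus P\subset Z$, and $V$ is affine over $\bar Z$. Replace $U$ by the preimage of $V$. A divisor removed in this way is saturated or equal to $Q_0$. This gives (G3).

On a fixed common resolution, the pullbacks of $K_{Z^\flat}+\Delta_k$ and $K_{Z^+}+\Delta_k^+$ differ by an exceptional divisor whose coefficients tend to $0$. The pair $(Z^+,\Delta^+)$ is klt and $-(K_{Z^+}+\Delta^+)$ is $\rho$-ample. Hence, if $t_k\to0$ slowly enough, $(1-t_k)\Delta_k^++t_k\Delta^+$ has these two properties as well. It satisfies the inequalities of (G4). Add a general ample $\Q$-divisor, with class tending to $0$, to make the log canonical divisor $\rho$-trivial. Then \eqref{cbf} gives (G4) for $\bar Z$.
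\end{proof}

\begin{proof}[Proof of Theorem \ref{structure'}]
Choose a good map $Y_m\dashrightarrow Z$ with $\dim Z$ minimal over all $m$. By Lemmas \ref{start} and \ref{step}, no member of $\cB_l$ is vertical over $Z_l$ for $l\geq m$. Write $p_l\colon X\dashrightarrow Z_l$ for the induced map. Its vertical prime divisors $Q$ correspond bijectively to the prime divisors of $Z_l$. Put $\Gamma_l=\sum_Q(1-1/m_Q)Q_{Z_l}$. By (G4), $(Z_l,\Gamma_l)$ is klt and $-(K_{Z_l}+\Gamma_l)$ is pseudo-effective.

Let $\omega$ be a rational top form on $Z_l$. The rational form $p_l^*\omega$ has order zero along horizontal divisors of $X$, and its divisor is $p_l^*(\operatorname{div}\omega+\Gamma_l)$. Let $D_l\in\Cl(X)$ be the class of this integral divisor. The components of $R_f$ and their images are horizontal, so $f^*D_{l+1}=D_l$. By Lemma \ref{basic}(1), the integers $\deg D_l$ tend to $0$. Increasing $m$, we may assume that $\deg D_m=0$.

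There is $c>0$ with $\deg p_m^*P\geq c\deg P$ for all prime divisors $P$ on $Z$. Indeed, on a resolution of $p_m$, the divisor dominating $P$ has degree bounded by a multiple of its degree on $X$. The inequality extends to pseudo-effective classes. Thus $K_Z+\Gamma_m\equiv0$, and so $K_Z+\Gamma_m\sim_\Q0$ \cite{Gon}.

The index one cover of $(Z,\Gamma_m)$ is klt with trivial canonical divisor, hence not uniruled. It has ramification index $m_Q$ over $Q_Z$ \cite[Lemma 4.12]{Yos19}. By Abhyankar's lemma it induces a quasi-\'etale cover of $X$. So $\dim Z\le q$, and the morphism $Z\to A$ is birational. Then $K_Z$ is effective with support the whole exceptional locus, which forces $Z=A$.

Put $Y=Y_m$. We now have an open set $U\subset Y$ that is affine over $A$. Take an effective ample $\Q$-divisor $H$ with $(Y,H)$ klt. Choose a projective compactification $\bar U$ of $U$ over $A$, to which a Cartier multiple of $K_U+H$ extends, and whose boundary is the support of an effective Cartier divisor $G$ that is ample over $A$. After subtracting a large multiple of $G$, the extended pair is sub-klt and has anti-ample log canonical divisor over $A$. Add a general relatively ample $\Q$-divisor to make it trivial over $A$, and take the crepant transform on $Y$. We obtain a sub-klt pair $(Y,H+C)$ with $K_Y+H+C\sim_{\Q,A}0$ and $C|_U\geq0$.

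Let $\Delta_k$ be the boundaries on $Y$ from Lemma \ref{start}. The negative part of $C$ is supported on members of $\cB_m$. So, for a fixed small $t>0$ and large $k$, the divisor $\Delta=tC+(1-t)\Delta_k$ is a klt boundary, and
\[
-(K_Y+\Delta)\sim_{\Q,A}tH-(1-t)(K_Y+\Delta_k)
\]
is ample over $A$. Hence $Y$ is of Fano type over $A$, and so is its birational contraction $X$.
\end{proof}

\section{$F$-liftability of varieties appearing in the MMP}

\subsection{Birational case and Fano case}

The first result extends \cite[Theorem 4.1]{Yos19} to Frobenius liftings.

\begin{prop}\label{birational}
Let $X$ be projective with an int-amplified endomorphism $f$, and let $X\dashrightarrow X'$ be a birational contraction. For almost all $\mu$, if $X'_{\bar\mu}$ is $F$-liftable (resp.~globally $F$-split), then so is $X_{\bar\mu}$.
\end{prop}

\begin{proof}
By Lemmas \ref{descent}(1) and \ref{basic}(3), we may assume that each contracted divisor $E$ satisfies $f^*E=e_EE$ with $e_E>1$. Pass to a reduction with $p\nmid\deg f$.

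Let $\delta$ be a $\delta$-map that is regular on $X'$. Since $\cO_{X,E}$ is essentially of finite type, there is $j$ such that all elements of $\delta(\cO_{X,E})$ have representatives with poles of order at most $j$. If $e_E^m>j$ for all $E$, the trace of $f^m$ sends these representatives into $\cO_{X,E}$. Over a divisor that is not contracted lie only divisors that are not contracted. So the $\delta$-map $(\deg f)^{-m}\Tr\circ\,\delta\circ(f^m)^*$ is regular in codimension one on $X$, and Lemma \ref{delta} applies. A Frobenius splitting is treated by the same formula.
\end{proof}

In the rest of this section we consider the following situation.
\begin{enumerate}
\item[$(*)$] $X$ is a klt projective variety, $\pi\colon X\to A$ is an algebraic fiber space onto an abelian variety, $-K_X$ is $\pi$-ample, and $f$, $g$ are int-amplified endomorphisms of $X$, $A$ with $\pi f=g\pi$.
\end{enumerate}
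The cone $\overline{NE}(X/A)$ is polyhedral. After iteration, $f_*$ multiplies each of its rays by a number greater than $1$. So we may assume that $R_f\sim K_X-f^*K_X$ is $\pi$-ample.

The classes $(f^j)^*K_X$ are torsion in $\Cl(X)/\Pic(X)$, which is finitely generated because $X$ has rational singularities. As in \cite[Proposition 4.5]{Yos19}, it follows that $C_0=\sum_{a\le j<b}(f^j)^*R_f$ is Cartier for some $a<b$. Put
\[
C_i=(f^{i(b-a)})^*C_0,\qquad C^{(N)}=\sum_{i<N}C_i\le R_{f^{a+N(b-a)}} .
\]
For any fixed Cartier divisor $H$, the divisor $C^{(N)}-H$ is $\pi$-ample when $N$ is large.

\begin{lem}\label{key}
Assume $(*)$. Let $\varepsilon\colon\cD\to\cO_X$ be a nonzero map of coherent sheaves. Suppose that, for every $m$ and every Cartier divisor $0\le C\le R_{f^m}$, there is a map
\[
\tau\colon f^m_*(\cD(C))\to\cD\quad\text{with}\quad\varepsilon\circ\tau=\Tr\circ\,\varepsilon .
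\]
Then $\pi_*\cD\to\cO_A$ is surjective. If $A$ is a point, then for almost all $\mu$ the same statement holds for all such $\cD$ on $X_{\bar\mu}$.
\end{lem}

\begin{proof}
In characteristic $p$ we may assume that $p>d=\deg f$, that $X$ is strongly $F$-regular \cite{Har}, and that the above properties of $f$ and $C_0$ persist.

We first show that a proper subvariety $Z$ which is totally invariant under $f^j$ lies in $R_{f^j}$. By reduction, it suffices to do so in characteristic $p$. Otherwise $f^j$ induces a finite endomorphism of $\cO_{X,Z}$ that is \'etale in codimension one. The transformation rule for the $F$-signature \cite[Theorem B]{CST} gives
\[
\deg(f^j|_Z)\cdot s(\cO_{X,Z})=d^j\cdot s(\cO_{X,Z}),
\]
and $s(\cO_{X,Z})>0$. However, $\deg(f^j|_Z)<d^j$. Indeed, if $H$ and $f^*H-\lambda H$ are ample with $\lambda>1$, then $((f^m)^*H)^{\dim Z}\cdot Z=O(\lambda^{-m}d^m)$.

Next we show that $\fa=\varepsilon(\cD)$ is the unit ideal. Let $\Sigma$ be its zero set. Suppose that $y\notin\Sigma$. Then the completion of $f_*\fa$ at $f(y)$ contains the idempotent of $y$. Its trace is the local degree at $y$, which is a unit, so $f(y)\notin\Sigma$. Thus $f^{-1}(\Sigma)\subset\Sigma$. By noetherianity equality holds, and $f^{-1}$ permutes the components of $\Sigma$.

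By the previous step, each component lies in infinitely many $C_i$. So, for large $N$, we have $1\in\fa(C^{(N)})$ at all generic points of $\Sigma$. Taking traces gives $1\in\fa$ at these points. Hence $\Sigma=\emptyset$.

Finally, Fujita vanishing gives $R^1\pi_*((\ker\varepsilon)(C^{(N)}))=0$ for large $N$. So $1\in\cO_X(C^{(N)})$ lifts to $\cD(C^{(N)})$ over every affine open subset of $A$. Apply $d^{-m}\tau$.
\end{proof}

\begin{thm}[Theorem \ref{fano}]\label{fano'}
Let $X$ be a klt Fano variety with an int-amplified endomorphism $f$. Then $X_{\bar\mu}$ is $F$-liftable for almost all $\mu$.
\end{thm}

\begin{proof}
We may assume that $\Lambda$ is smooth over $\Z$. Then $\bar\mu$ lifts to the Witt vectors of length two. So the reduction, again written $(X,f)$, has a flat lifting $(\widetilde X,\widetilde f)$.

Let $\cD$ be the sheaf of pairs $(c,\delta)$, where $c\in\cO_X$ and $\delta\colon\cO_{\widetilde X}\to\cO_X$ satisfies
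\[
\delta(a+b)=\delta a+\delta b+c\,\gamma(a,b),\qquad\delta(ab)=a^p\delta b+b^p\delta a .
\]
It is an $\cO_X$-module by multiplication of values. A pair is determined by $c$ and the values of $\delta$ on finitely many local generators, subject to linear relations, so $\cD$ is coherent. Put $\varepsilon(c,\delta)=c$.

The sections with $c=1$ are exactly the Frobenius liftings $a\mapsto a^p+p\delta(a)$. These exist on smooth affine open sets, so $\varepsilon\neq0$. For $C\le R_{f^m}$ the trace maps $f^m_*\cO_X(C)$ to $\cO_X$. By its $\cO_X$-linearity,
\[
\tau(c,\delta)=\bigl(\Tr c,\ \Tr\circ\,\delta\circ(\widetilde f^m)^*\bigr)
\]
defines a map $f^m_*(\cD(C))\to\cD$. Lemma \ref{key} gives a global section with $c=1$.
\end{proof}

\subsection{Fano fibrations over abelian varieties}

Slopes on $A$ refer to a fixed ample divisor $H_A$. We will use the following remark. If a vector bundle with $\mu_{\min}\geq0$ surjects onto a bundle of degree zero, then the kernel has $\mu_{\min}\ge0$. Indeed, a negative quotient of the kernel would push out to a negative quotient of the bundle.

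\begin{lem}\label{torsor}
Let $G$ be a connected linear algebraic group, and $\cG$ a $G$-torsor over $A$ with $\mu_{\min}(\ad\cG)\geq0$. Let $M$ be an affine $G$-scheme of finite type whose stabilizers contain no nontrivial unipotent element. If there is an equivariant morphism $s\colon\cG\to M$, then $\cG$ reduces to a subgroup whose identity component is a torus.
\end{lem}

\begin{proof}
Let $G=U\rtimes G_{\rm red}$ be a Levi decomposition. The bundle $\ad(\cG/U)$ is a quotient of $\ad\cG$ of degree zero, so it is semistable. By \cite{RR}, irreducible representations of $G_{\rm red}$ then give semistable bundles, with slope linear in the central character. So there is a central cocharacter $\lambda$ of $G_{\rm red}$ such that the slope is a fixed positive multiple of the $\lambda$-weight.

By the remark above, the bundle associated with $\Lie U$ has $\mu_{\min}\geq0$. So the $\lambda$-weights are nonnegative on the abelianization of $\Lie U$, and hence on $\Lie U$. Thus $G=U^+\rtimes G_0$, where $G_0$ is the centralizer of $\lambda$ and $\Lie U^+$ has positive weights. For any representation $W$ of $G$, the weight filtration $W^{\geq j}$ is $G$-stable. Its graded pieces give semistable bundles whose slopes have the sign of $j$.

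Embed $M$ as a closed invariant subscheme of such a $W$. Then $s$ takes values in $W^{\geq0}$. Put $s_0=\lim_{t\to0}\lambda(t)s$. It maps $\cG$ to $M\cap W^0$ and is equivariant for $G\to G_0$. Let $Z$ be the closure of its image. The equations of a proper invariant closed subset $Z'\subset Z$ give a nonzero section of a semistable bundle of degree zero. Such a section has no divisorial zeros, so $s_0^{-1}(Z')$ has codimension at least two.

Therefore $Z$ has no nonconstant invariant rational function. By Rosenlicht's theorem it has a dense orbit $G_0x$. The stabilizer $H\subset G_0$ of $x$ has no nontrivial unipotent element, so $H^\circ$ is a torus and $G_0x$ is affine. The open immersion $s_0^{-1}(G_0x)\subset\cG$ is affine, and its complement has codimension at least two. So it is surjective. Thus $s_0^{-1}(x)$ is a reduction of $\cG$ to $U^+\rtimes H$, and $s$ maps it to $x+W^{>0}$.

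The stabilizer of $x$ in $U^+$ is trivial. Choose an $H$-stable complement $N$ of $(\Lie U^+)x$ in $W^{>0}$. The map
\[
U^+\times N\to x+W^{>0},\qquad(u,y)\mapsto u(x+y),
\]
is a $\lambda$-equivariant map of positively graded affine spaces with invertible differential at the origin. So it is an isomorphism. Projection to $U^+=(U^+\rtimes H)/H$ now reduces the torsor to $H$.
\end{proof}

\begin{thm}\label{bundle}
Assume $(*)$. There are a klt Fano variety $X_0$ with an int-amplified endomorphism, a torus $T$ acting on $X_0$, an isogeny $A'\to A$ and a $T$-torsor $\mathcal T$ over $A'$ such that $X\times_AA'\simeq(\mathcal T\times X_0)/T$.
\end{thm}

\begin{proof}
We may assume that $\dim A>0$.

\emph{Step 1: local triviality.} Let $\cD$ be the sheaf of pairs $(c,s)$, where $s\colon\pi^*T_A\to T_X$ satisfies $d\pi\circ s=c\cdot\mathrm{id}$. If a vector field $\xi$ has poles bounded by $R_{f^m}$, then $\Tr\circ\,\xi\circ(f^m)^*$ is a regular vector field. Applying this to $s\circ(dg^m)^{-1}$ gives maps $\tau$ as in Lemma \ref{key}. So vector fields on $A$ lift to $X$ locally over $A$.

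Their flows trivialize $\pi$ in the analytic topology. All fibers are therefore isomorphic to one klt Fano variety $X_0$. As $g$ is int-amplified, it has a fixed point, so $X_0$ has an int-amplified endomorphism. The scheme of isomorphisms from $X_0$ to the fibers is a torsor over $A$ under the linear algebraic group $\Aut(X_0)$. Its Atiyah algebra is $\cE=\pi_*T_X$.

\emph{Step 2: a reduction with $\mu_{\min}(\ad)\ge0$.} Put $X_m=X\times_{A,g^m}A$. Then $f^m$ factors through a finite morphism $h_m\colon X\to X_m$ over $A$. The normalized trace of $h_m$ gives a map $\cE\to(g^m)^*\cE$ that is compatible with the surjections onto $T_A$.

Let $\cE^{\geq0}$ be the nonnegative part of the Harder--Narasimhan filtration. Compute slopes with respect to $(g^m)^*H_A$ and divide them by $\deg g^m$. The slopes of $(g^m)^*(\cE/\cE^{\geq0})$ are then negative and independent of $m$. The lower limit of the minimal slope of $\cE$ is nonnegative, since $\cE(cH_A)$ is globally generated for some $c$, and Lemma \ref{basic}(1) applies to $g$. So, for large $m$, $\cE$ maps into $(g^m)^*\cE^{\geq0}$. Hence $\cE^{\geq0}\to T_A$ is surjective. Its kernel $\mathcal K$ has $\mu_{\min}\geq0$.

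The bracket induces an $\cO_A$-linear map $\bigwedge^2\cE^{\geq0}\to\cE/\cE^{\geq0}$, which vanishes by slopes. So the flows of sections of $\cE^{\geq0}$ preserve $\mathcal K$, and they act transitively on the base. Thus $\mathcal K$ is a subbundle of the adjoint bundle, and its fibers are all conjugate to one subspace of $\Lie\Aut(X_0)$.

This gives a reduction $\cG_1$ of the torsor to the normalizer $G_1$ of that subspace, and $\cE^{\geq0}$ is tangent to $\cG_1$. The bracket defines a connection on $\ad\cG_1/\mathcal K$. A bundle with a connection on an abelian variety is semistable of degree zero, because the connection preserves its Harder--Narasimhan filtration. So $\mu_{\min}(\ad\cG_1)\geq0$.

\emph{Step 3: a reduction to a torus.} Let $H=-rK_{X_0}$ be very ample and put $N=\dim|H|$. Choose $m$ such that, on a fiber, $h_m^*H-NH$ is ample. The fibration $X_m\to A$ satisfies $(*)$ for $f\times g$. So Step 2 gives a reduction $\cG_2$ of its torsor to a group $G_2$. After an isogeny we may assume that $G_1$ and $G_2$ are connected. They then act trivially on the discrete group $\Pic(X_0)$, so $H'=h_m^*H$ is a well-defined class on $X_0$.

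Let $M$ be the scheme of morphisms $h\colon X_0\to X_0$ with $h^*H\sim H'$. Fix $\dim X_0+1$ sections of $H$ without common zeros. In the projective space of linear maps $H^0(H)\to H^0(H')$, the scheme $M$ is closed in the complement of the resultant of their images. So $M$ is affine. The morphism $h_m$ defines a $(G_1\times G_2)$-equivariant map $\cG_1\times_A\cG_2\to M$.

Suppose that a subgroup $\mathbb G_a\subset G_1\times G_2$ fixes $h\in M$. As $h$ is surjective, $\mathbb G_a$ acts nontrivially on the source. The closure $C$ of a general orbit maps birationally onto the closure of an orbit in $\mathbb P^N$, which has degree at most $N$. This contradicts $H'\cdot C>N$.

Lemma \ref{torsor} now reduces $\cG_1\times_A\cG_2$, and hence $\cG_1$, to a finite extension of a torus. A further isogeny removes the finite part.
\end{proof}

\section{General case}

\begin{thm}[Theorem \ref{main}]\label{main'}
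Let $X$ be a normal projective variety with an int-amplified endomorphism. For almost all $\mu$, the following are equivalent: \textup{(1)} $X_{\bar\mu}$ is $F$-liftable; \textup{(2)} $X_{\bar\mu}$ is globally $F$-split; \textup{(3)} $A(X)_{\bar\mu}$ is ordinary.
\end{thm}

\begin{proof}
Take $X\leftarrow\widetilde X\leftarrow\widehat X\to A$ as in Theorem \ref{structure}. By \cite{BCHM}, $\widehat X$ has only finitely many birational contractions over $A$. One of them is the relative anticanonical model $X'$, which is klt.

Lemma \ref{descent} gives birational contractions $X'=X'_0,X'_1,\dots$ of $\widehat X$ and finite morphisms $X'_l\to X'_{l+1}$ induced by $f$. They are of klt type by Lemma \ref{norm}, so they map to $A$. Hence $X'_a=X'_b$ for some $a<b$. Normalizing in the extension given by $f^a$, we get $X'_0=X'_{b-a}$. Thus an iterate of $f$ is an endomorphism of $X'$. It is int-amplified, as this property is invariant under equivariant birational maps \cite{Men}. So $X'\to A$ satisfies $(*)$.

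Write $X''=X'\times_AA'=(\mathcal T\times X_0)/T$ as in Theorem \ref{bundle}. We spread out all these data and pass to almost all $\mu$. In particular $p$ does not divide the degrees of $\widetilde X\to X$ and $A'\to A$. Note that ordinarity is invariant under isogeny.

The implication (1)$\Rightarrow$(2) is Lemma \ref{delta}.

Assume (2). A splitting lifts to the quasi-\'etale cover $\widetilde X_{\bar\mu}$; see the proof of \cite[Proposition 2.9]{Yos19}. So $\widehat X_{\bar\mu}$ is globally $F$-split by Proposition \ref{birational}. Pushing forward a splitting shows that $A_{\bar\mu}$ is globally $F$-split, that is, ordinary \cite{MS}.

Assume (3). By \cite[Appendix]{MS}, $A'_{\bar\mu}$ has a lifting with a Frobenius lifting $\widetilde F$, and every line bundle has a lifting $\widetilde{\mathcal L}$ with $\widetilde F^*\widetilde{\mathcal L}\simeq\widetilde{\mathcal L}^{\otimes p}$. So $\mathcal T_{\bar\mu}$ is $F$-liftable. By Theorem \ref{fano'}, so is $(\mathcal T\times X_0)_{\bar\mu}$. Lemma \ref{descend} passes this property to $X''_{\bar\mu}$ and then to $X'_{\bar\mu}$. Proposition \ref{birational} passes it to $\widehat X_{\bar\mu}$. Lemma \ref{descend} finally passes it to $\widetilde X_{\bar\mu}$ and $X_{\bar\mu}$.
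\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Abelian varieties of dimension at most two have a dense set of ordinary reductions \cite{Ogu}, so Theorem \ref{main'} applies. If $\dim A(X)=\dim X$, then $\widetilde X$ is not uniruled, so $X$ is Q-abelian by \cite[Theorem 6.3]{Men}. If $X$ is of Fano type, then so is $\widetilde X$, which is therefore rationally connected, and $A(X)=0$.

(2) By Theorem \ref{structure'}, $\widehat X$ is of klt type. So it is of Calabi--Yau type by \cite[Corollary 1.3]{Yos26}. Push a log Calabi--Yau boundary forward to $\widetilde X$, and apply Lemma \ref{norm} to $\widetilde X\to X$.
\end{proof}

\end{document}
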